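\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bor}{\mathfrak{b}}
\newcommand{\out}{\mathfrak{o}}
\newcommand{\zm}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Complete Bosonization of Orbifold Conformal Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the free field representation of WZW conformal blocks is complete, for untwisted and twisted affine Lie algebras and for curves of any genus. At every positive integer level, the space of conformal blocks is isomorphic to the space of all $p$-forms of the first kind on a configuration space, with coefficients in a local system of abelian theta functions. There are no such forms of lower degree. The isomorphism takes the projectively flat connection on conformal blocks to the Gauss--Manin connection. We write out the result for $A_2^{(2)}$.
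\end{abstract}

\section{Introduction}

Wakimoto modules \cite{WAK,FF} express the currents of an affine Lie algebra through free fields. Szczesny \cite{Sz1} constructed them for twisted affine Lie algebras, and suggested using them to bosonize orbifold models. To bosonize a model is to write its conformal blocks as integrals, over the positions of screening operators, of forms whose monodromy is that of a free boson. One wants to attach such a form to every block. Conversely, one wants a description of the forms which arise that makes no reference to representations of the affine algebra.

Much is known for untwisted algebras in genus zero. The forms were constructed in \cite{SV,FSV}. They are of the first kind, meaning that they extend holomorphically to a smooth compactification of a finite cover of the configuration space. This was proved by Ramadas \cite{Ra} for $\mathfrak{sl}_2$ and by Belkale \cite{Be} in general. The converse was proved by Looijenga \cite{Lo} for $\mathfrak{sl}_2$, and by Belkale and Mukhopadhyay \cite{BM} for classical Lie algebras and $G_2$. A version of \cite{SV} for diagram automorphisms is given in \cite{VY}.

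In higher genus there are the integral formulas of \cite{FV} for elliptic curves and Gaw\k{e}dzki's formula \cite{Ga} for the scalar product of $SU(2)$ blocks. Blocks are realized as subquotients of geometric local systems in \cite{BFS}, and abstract Hodge structures on them are constructed in \cite{Go}. Belkale and Fakhruddin \cite[Question 4.24]{BF} ask for a motivic realization of Hodge type $(p,0)$.

In this paper we characterize the integrands for every simple Lie algebra $\g$, every positive integer level and every genus, and for the orbifold by any finite group $\Gamma$ which stabilizes a Borel subalgebra of $\g$. This covers all cyclic orbifolds, and so all twisted affine Lie algebras. Let $\V$ be the space of conformal blocks on a pointed $\Gamma$-curve. We define a configuration space $\Conf$ of screening points, a local system $\LL$ of theta functions on it with finite monodromy, and an integer $p$. Write $H^{j,0}(\Conf,\LL)$ for the space of $j$-forms of the first kind. Our main result, Theorem \ref{main}, is that
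\[
\V\ \cong\ H^{p,0}(\Conf,\LL),\qquad H^{j,0}(\Conf,\LL)=0\quad\text{for } j<p .
\]
The isomorphism is horizontal. Thus orbifold conformal blocks, with their connection, can be defined by abelian data alone. As by-products we obtain an explicit flat metric on them and their geometric origin. We do not determine the other Hodge components of the cohomology of $\LL$.

We work in the picture dual to Wakimoto induction, and couple the affine algebra to ghosts for its nilpotent subalgebra. The commutant of the free boson then contains the $N=2$ algebra of Kazama and Suzuki \cite{KS}. Our forms are the descent forms of this theory in the sense of topological field theory \cite{Wi}, and their regularity comes from the unitarity bound of \cite{LVW}. Unlike the forms of \cite{SV}, they are not of top degree. This is what drives the converse: a form of the first kind is automatically closed, and closedness turns out to be the Ward identity for the positive root currents. The recovery of currents from the poles of a form follows the functional models of Feigin and Stoyanovsky \cite{FSt}. Restricting blocks to very unstable Borel bundles is familiar from \cite{Th}.

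\section{Twisted Affine Lie Algebras and Conformal Blocks}

Let $\g=\n_-\oplus\h\oplus\n_+$ be a simple Lie algebra with simple roots $\alpha_i$, $i\in I$, and let $\bor_\pm=\h\oplus\n_\pm$. We identify $\h$ with $\h^*$ by the invariant form for which long roots have square length $2$. Fix an integer $k\geq1$ and put
\[
\kappa=k+h^\vee,\qquad \Delta(\mu)=\frac{(\mu,\mu+2\rho)}{2\kappa}.
\]
Choose root vectors with $(e_\alpha,f_\alpha)=1$, $e_\alpha^\dagger=f_\alpha$ and $[e_\alpha,e_\beta]=N_{\alpha\beta}e_{\alpha+\beta}$, where $\dagger$ is the compact anti-involution and the $N_{\alpha\beta}$ are real. Write $f_i=f_{\alpha_i}$.

Let $\Gamma$ be a finite group acting on $\g$ and preserving $\n_\pm$, $\h$ and $\dagger$. Every action of a finite group which stabilizes a Borel subalgebra is conjugate to one of this kind. The group $\Gamma$ permutes $I$.

Let $X\to S$ be a family of smooth connected projective curves of genus $g_X$ over a smooth connected complex variety, with a faithful action of $\Gamma$ on each fibre. Let $\Sigma=X/\Gamma$, of genus $g_\Sigma$. We often write $X$ and $\Sigma$ for the fibres over $s\in S$. Let $P_1,\dots,P_n$, $n\geq 1$, be sections with disjoint orbits, and assume that these orbits contain all ramification points.

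If $P_j$ has stabilizer $\Gamma_j$ of order $e$, and $\zeta$ is a coordinate on $\Sigma$ at its image, the twisted affine algebra at $P_j$ is the central extension of $\g((\zeta^{1/e}))^{\Gamma_j}$ by the cocycle $\Res_{\zeta=0}(dx,x')$. Fix an irreducible integrable highest weight module $\mathcal H_j$ of level $k$ over it. The space of conformal blocks $\V_s$ consists of the functionals on $\bigotimes\mathcal H_j$ which are invariant under the equivariant regular maps $X\setminus\bigcup\Gamma P_j\to\g$.

These spaces form a vector bundle $\V$ on $S$ with a projectively flat connection. They do not change if we add unramified points carrying the integrable vacuum module $L_k(\g)$. See \cite{TUY} for $\Gamma=1$, and \cite{Sz2} and \cite[Theorems A and C]{HK} in general.

\section{Vertex Algebras and Twisted Modules}

\subsection{The $bc$ System and the Supercurrents}

Let $\Lambda$ be the vertex superalgebra generated by odd fields $b_\alpha(z)=\sum b_{\alpha,n}z^{-n-1}$ and $c^\alpha(z)=\sum c^\alpha_nz^{-n}$, $\alpha>0$, with $b_\alpha(z)c^\beta(w)\sim\delta_{\alpha\beta}/(z-w)$. The group $\Gamma$ acts on the $b_\alpha$ as on the $e_\alpha$, and on the $c^\alpha$ as on the $f_\alpha$. We define $c^x$ linearly in $x\in\n_-$ by $c^{f_\alpha}=c^\alpha$. At $P_j$ there is a twisted Fock module $\Lambda_j$, whose vacuum is killed by the $b_n$ with $n\geq0$ and the $c_n$ with $n>0$.

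Let $V^k(\g)$ be the universal affine vertex algebra. In $V^k(\g)\otimes\Lambda$ and in $L_k(\g)\otimes\Lambda$ we have the total stress tensor $T$ and the fields
\begin{align*}
H_h&=h+\sum_\alpha(\alpha,h):\!b_\alpha c^\alpha\!:, &
Q&=\sum_\alpha e_\alpha c^\alpha-\tfrac12\sum_{\alpha,\beta}N_{\alpha\beta}c^\alpha c^\beta b_{\alpha+\beta},\\
F_x&=x+\sum_\beta c^{[x,f_\beta]}b_\beta, &
\kappa G&=\sum_\alpha f_\alpha b_\alpha-\tfrac12\sum_{\alpha,\beta}N_{\alpha\beta}c^{\alpha+\beta}b_\beta b_\alpha,
\end{align*}
where $h\in\h$ and $x\in\n_-$. The $H_h$ form a Heisenberg algebra of level $\kappa$. Together with the $F_x$ they form a current algebra for $\bor_-$, acting on the $c^x$ by the adjoint action. We call an eigenvalue of $H_0$ a \emph{charge}. A vector of definite charge is \emph{$H$-primary} if it is killed by all $H_n$, $n>0$. Put
\[
T^H=\frac1{2\kappa}:\!(H,H)\!:-\frac1\kappa\partial H_\rho,\qquad T'=T-T^H,
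\]
with modes $L^H_n$ and $L'_n$.

We use the Kazama--Suzuki construction for the flag manifold \cite{KS,HT}, in its topologically twisted form. It states that the $\Gamma$-invariant fields $Q=\sum Q_nz^{-n-1}$ and $G=\sum G_nz^{-n-2}$ are primary of weights $1$ and $2$, commute with $H$, and satisfy
\begin{equation}\label{KS}
Q_0^2=0,\qquad [G_m,G_n]_+=0,\qquad [Q_0,G_n]_+=L'_n .
\end{equation}
Write $c^i=c^{\alpha_i}$ and $F_i=F_{f_i}$. A single contraction gives $\kappa G_{-1}c^i=F_i$.

Let $v_j\in\mathcal H_j\otimes\Lambda_j$ be the product of the highest weight vector and the vacuum. Its charge $\mu_j\in\h^{\Gamma_j}$ is rational.

Let $E_i\in L_k(\g)\otimes\Lambda$ be the image of the vacuum under spectral flow by $\alpha_i^\vee$. It is an even decomposable vector of charge $\kappa\alpha_i^\vee$. It is killed by $x_n$ ($x\in\g_\alpha$, $\alpha$ any root) and by $b_{\alpha,n}$ for $n\geq-(\alpha,\alpha_i^\vee)$, and by $c^\alpha_n$ for $n>(\alpha,\alpha_i^\vee)$.

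\begin{lemma}\label{vectors}
(i) The vectors $v_j$, $c^i$, $E_i$ are $H$-primary, and are killed by $Q_0$ and by $G_n$, $n\geq0$. Moreover $G_{-1}E_i=L'_{-1}E_i=0$.

(ii) Let $v$ be $v_j$ or the vacuum of $L_k(\g)\otimes\Lambda$, and let $\mu$ be its charge. Let $w\neq0$ be a vector of charge $\mu'$ in the same module, whose conformal weight exceeds that of $v$ by $n$. Then $n\geq\Delta(\mu')-\Delta(\mu)$. If equality holds, then $G_0w=0$.
\end{lemma}

\begin{proof}
(i) The factors of each monomial in $Q_0$ or $G_n$ supercommute. For $v_j$ and $E_i$, adding up mode numbers shows that one of the factors kills the vector. For $c^i$, we use that $\alpha_i$ is not a sum of two positive roots, and that $c^i$ spans the vectors of charge $-\alpha_i$ and weight at most $0$.

(ii) Integrable highest weight modules are unitary \cite[Theorem 11.7]{Kac}. So are the Fock modules, with $b_{\alpha,n}^\dagger=c^\alpha_{-n}$. The formulas give $Q_0^\dagger=\kappa G_0$. Hence $L_0'=\kappa(G_0^\dagger G_0+G_0G_0^\dagger)$ is non-negative, and $G_0$ kills its kernel. On vectors of charge $\mu'$, the operator $L_0^H$ is the sum of $\Delta(\mu')$, a constant depending only on the twist, and a non-negative operator which kills $H$-primary vectors. Since $L_0'v=0$, the claim follows.
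\end{proof}

\subsection{Correlation Functions}

The equivariant $\n_+$-valued functions and $\n_-$-valued $1$-forms on $X\setminus\bigcup\Gamma P_j$ act on $\bigotimes\Lambda_j$ through $b$ and $c$. By Serre duality they form a maximal isotropic subspace. There is therefore a non-zero invariant functional $\psi_\Lambda$, unique up to a scalar.

For $\psi\in\V_s$, the block $\psi\otimes\psi_\Lambda$ extends uniquely when we add points in distinct free orbits carrying $L_k(\g)\otimes\Lambda$. We denote its values by $\langle\cdots\rangle$ and use their standard properties \cite{FB,FS}. They are meromorphic in the added points, with poles only where orbits meet. They are unchanged when an insertion $a(x)$ is replaced by $(\gamma a)(\gamma x)$, and changes of coordinates act through the Virasoro algebra. When several points approach a point carrying a vector $w$, the expansion is obtained by applying the (twisted) vertex operators to $w$.

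Locally on $S$, choose a meromorphic function $z$ on $\Sigma$ with simple critical points and simple poles, away from the $P_j$. Add to the $P_j$ one point of $X$ over each critical point and each pole, carrying the vacuum. We call all these points \emph{fixed}, and any further points \emph{moving}. For a fixed or moving point $P_a$ put $z_a=z(P_a)$, and use the coordinate $\zeta_a=z-z_a$, $(z-z_a)^{1/2}$ or $1/z$, as appropriate.

Changing $z_a$ is the deformation given by the vector field $\partial_z$ near $P_a$. Let $T_a$, $T'_a$, $T_a^H$, $G_a$ be the corresponding modes acting at $P_a$. Thus $T_a=L_{-1}$, except that $T_a=\frac12L_{-2}$ at a critical point. By the definition of the connection, $\psi$ is projectively horizontal when
\begin{equation}\label{horizontal}
d\langle w\rangle=\sum_a dz_a\,\langle T_aw\rangle+\chi\,\langle w\rangle
\end{equation}
for all $w$, where $\chi$ is a scalar $1$-form on $S$. Poles of $z$ are omitted from such sums. Choosing $\chi$ amounts to choosing a connection in the projective class.

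Finally, since $L_1H_{h,-1}\vac=2(\rho,h)\vac$, the $\h$-valued field $H$ transforms by
\begin{equation}\label{anomaly}
H^{(\zeta)}d\zeta=H^{(z)}dz+\rho\, d\log(dz/d\zeta).
\end{equation}
Inside a correlator, $H(x)$ will always mean the $1$-form $H^{(z)}dz$.

\subsection{Screening Points}\label{points}

Fix an integer $m\geq2g_X+1$. We use two kinds of moving points, each with a colour in $I$.

The points $y_l$ carry the vectors $E_{j_l}$, where the colours satisfy $\sum_l\alpha_{j_l}^\vee=2m\rho^\vee$. They define divisors on $X$,
\[
\mathcal D_\alpha=\sum_{l}\sum_{\gamma\in\Gamma}(\alpha,\gamma\alpha^\vee_{j_l})\,\gamma y_l,\qquad \deg\mathcal D_\alpha=2m|\Gamma|\,\mathrm{ht}(\alpha).
\]
Let $\mathcal N=\bigoplus_{\alpha>0}e_\alpha\,\mathcal O(\mathcal D_\alpha)$ and $\zm=H^0(X,\mathcal N)^\Gamma$. As $H^1(X,\mathcal N)=0$, the number $D=\dim\zm$ does not depend on $s$ or $y$.

The \emph{screening points} $t_1,\dots,t_N$ have colours $i_1,\dots,i_N$. We call the colouring \emph{neutral} if
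\begin{equation}\label{neutral}
\sum_j\mu_j+2m\kappa\rho^\vee-\sum_a\alpha_{i_a}-(2g_\Sigma-2)\rho
\end{equation}
has $\Gamma$-average zero. Pairing with $\rho^\vee$ shows that this determines $N$. We put
\[
p=N-D .
\]
A coloured point gives a point of the curve $Z=(X\times I)/\Gamma$. Let $\Conf_s$ be the space of neutral unordered $N$-tuples in $Z$ whose images in $\Sigma$ are distinct and avoid $P_1,\dots,P_n$. It is empty if there is no neutral colouring.

Let $q$ be one more moving point, with $z(q)=0$. Let $\out_+$ be the space of invariant sections of $\mathcal N$ over $X\setminus\Gamma q$. Since $H^1(X,\mathcal N(-2\Gamma q))=0$,
\begin{equation}\label{onto}
\out_++z^2\n_+[[z]]=\n_+((z)),\qquad \out_+\cap\n_+[[z]]=\zm .
\end{equation}
Insert the ghost factors of the $v_j$ and $E_{j_l}$ into $\psi_\Lambda$. We obtain a non-zero functional on the copy of $\Lambda$ at $q$, again denoted $\psi_\Lambda$. It is invariant under $b(\out_+)$ and $c(\out_+^\perp)$.

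By (\ref{onto}), this functional is determined by its restriction to the subspace $\Lambda_c$ generated by the modes of $c$. This subspace is the exterior algebra of the continuous dual of $\n_+[[z]]$. The restriction factors through $\bigwedge\zm^*$ and vanishes on contractions with $\zm$. So it is the projection
\begin{equation}\label{ghost}
\Lambda_c\longrightarrow{\textstyle\bigwedge^D}\zm^*\cong\C .
\end{equation}
In particular $\psi_\Lambda$ is supported in ghost number $D$.

\section{The Free Boson}

We now construct the local system $\LL$. This is an equivariant version of chiral bosonization \cite{VV}.

\subsection{Gaussian Blocks}

Fix a neutral colouring. To each point $P_a$ attach a charge $\mu_a$. It is $\mu_j$ at a marked point, $-\rho$ at a critical point of $z$, $2\rho$ at a pole, $-\alpha_i$ at a screening point of colour $i$, and $\kappa\alpha^\vee_{j_l}$ at $y_l$. By (\ref{neutral}) there exist equivariant $\h$-valued $1$-forms $\eta$ on $X$, holomorphic off the orbits of the $P_a$, with $\eta=(\mu_a+o(1))\,d\log\zeta_a$ at $P_a$.

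Choose invariant cycles $A_l,B_l$, $1\leq l\leq r$, with coefficients in $\h_\Q$ and avoiding the $P_a$. We require them to form a symplectic basis of $H_1(X,\h_\Q)^\Gamma$, scaled so that $A_l\cdot B_l=1/(\kappa|\Gamma|)$. For $\nu\in\C^r$, let $\eta_\nu$ be the form as above with $A$-periods $2\pi i\nu$. Then
\[
\eta_\nu=\eta_0+2\pi i\sum\nu_l\omega_l,\qquad \oint_B\eta_\nu=2\pi i(\tau\nu+u).
\]
Here the $\omega_l$ are the normalized equivariant holomorphic forms, $\tau$ is symmetric with $\im\tau>0$, and the second formula defines $u\in\C^r$.

Let $C$ be an invariant rational $1$-chain which bounds the residue divisor of $\eta_\nu$ and has intersection number zero with all $A_l,B_l$. Define
\[
\log\Pi_\nu=\frac1{2\kappa|\Gamma|}\int_C\eta_\nu+\frac12\,\nu\cdot\oint_B\eta_\nu ,
\]
where the terms $\mu_a\log\zeta_a$ of the primitive are dropped at the ends of $C$. Residues below are taken on $\Sigma$.

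\begin{lemma}\label{gauss}
(i) We have $\Pi_\nu=\Pi_0\exp(\pi i\,\nu\cdot\tau\nu+2\pi i\,\nu\cdot u)$, and
\begin{equation}\label{rauch}
d\log\Pi_\nu=\frac1{2\kappa}\sum_adz_a\Res_{P_a}\frac{(\eta_\nu,\eta_\nu)}{dz}.
\end{equation}

(ii) As a function of $y$, the map $u$ is a submersion. A multivalued holomorphic function of $y$ which is locally a function of $u$ is an entire function of $u$.

(iii) Continuation along a loop of the moving points replaces $\eta_\nu$ by $\eta_{\nu+\mathbf b}$ and $\Pi_\nu$ by $\varepsilon e^{2\pi i\mathbf a\cdot\nu}\Pi_{\nu+\mathbf b}$. Here $\mathbf a,\mathbf b\in\Q^r$ and $\varepsilon$ is a root of unity.
\end{lemma}

\begin{proof}
(i) Riemann's bilinear relation gives $\int_C\omega_l=\kappa|\Gamma|u_l$, which is the first formula.

The second is Rauch's variational formula. Let $\phi$ be a primitive of $\eta=\eta_\nu$, with regularized value $\phi_0$ at each pole. Let a dot denote $\partial/\partial z_a$ at fixed $z$. Then $\dot\phi=-\eta/dz+\dot\phi_0+o(1)$ near $\Gamma P_a$, and $\dot\phi=\dot\phi_0+o(1)$ near the other poles. The form $\dot\eta$ has no residues and no $A$-periods. The bilinear relation for $\dot\eta$ and $\eta$ therefore reads
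\[
\frac{\partial}{\partial z_a}\int_C\eta-|\Gamma|\Res_{P_a}\frac{(\eta,\eta)}{dz}=-\kappa|\Gamma|\,\nu\cdot\oint_B\dot\eta ,
\]
which is (\ref{rauch}).

(ii) By (i), the differential of $u$ in $y_l$ is $(\alpha_{j_l}^\vee,\omega(y_l))$. Pairing with the simple coroots identifies the equivariant holomorphic forms with $H^0(Z,\Omega^1)$. Hence $u$ is the Abel map of the divisor $\sum_l(y_l,j_l)$ on $Z$.

This divisor has degree at least $2g_X+1$ on each component of $Z$, so it is non-special and very ample. The allowed divisors are those whose points have distinct images in $\Sigma$ and avoid the other $P_a$. They form a dense open subset of every linear system of this multidegree. Their map to the Jacobian is thus a surjective submersion with connected fibres. A germ of a function of $u$ as in the statement can therefore be continued along every path in $\C^r$, and so is entire.

(iii) The transported cycles differ from $A_l,B_l$ by rational combinations of small circles around the poles. This gives the claim about $\eta_\nu$. The transported chain differs from $C$ by a rational cycle. So the transported $\log\Pi_\nu$ differs from $\log\Pi_{\nu+\mathbf b}$ by $2\pi i$ times a rational affine function of $\nu$ and $\tau(\nu+\mathbf b)+u$. Both satisfy (\ref{rauch}) with the same $\eta$, so the difference does not depend on $y$. By (ii), the second argument does not occur.
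\end{proof}

Let $\varpi(x,x')$ be the symmetric $\h\otimes\h$-valued bidifferential which is equivariant in each variable, has zero $A$-periods, and has as its only poles the double poles of $H(x)H(x')$ along $x\in\Gamma x'$. Define $W_\nu(x_1,\dots,x_l)$ by Wick's rule. It is the sum over all partial pairings of the $x$'s, with a factor $\varpi$ for each pair and a factor $\eta_\nu$ for each unpaired point.

At a moving point, comparison of poles and periods gives $\kappa\,\partial\eta_\nu/\partial z_a=(\mu_a,\varpi(P_a,\cdot))/dz$. Together with (\ref{rauch}) this yields
\begin{equation}\label{translate}
\frac{\partial}{\partial z_a}\bigl(\Pi_\nu W_\nu(x_1,\dots,x_l)\bigr)=\frac1\kappa\,\mathrm{CT}_{x=P_a}\bigl(\mu_a,\Pi_\nu W_\nu(x,x_1,\dots,x_l)\bigr),
\end{equation}
where $\mathrm{CT}$ is the constant term of the coefficient of $dz(x)$.

\subsection{Theta Functions}

Let $\T_t$ be the space of single-valued functions of $y$ of the form $\Pi_0\,\theta(u)$ with $\theta$ entire. We regard them as differentials of weight $\Delta(\kappa\alpha^\vee_{j_l})$ in $y_l$, trivialized by $dz$.

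The pairs $(\mathbf a,\mathbf b)$ coming from loops of the $y_l$ form a lattice of rank $2r$. So $\theta$ is a theta function for the corresponding complex torus, and it has a Fourier expansion
\[
\Pi_0\,\theta(u)=\sum_{\nu\in\Q^r}\theta_\nu\Pi_\nu .
\]
The sequences $(\theta_\nu)$ which occur are those fixed by the transformations of Lemma \ref{gauss}(iii) for loops of the $y_l$. They form a finite-dimensional space which does not vary with $(s,t)$. We give it the norm $\sum|\theta_\nu|^2$, summed over $\nu$ modulo the lattice of the $\mathbf b$'s.

\begin{lemma}\label{theta}
(i) The space $\T_t$ does not depend on $z$, the cycles, or the branches. The coefficients $(\theta_\nu)$ for two choices differ by a constant unitary matrix times a function on $S$.

(ii) For fixed $s$, the flat structure in which the $\theta_\nu$ are constant has finite monodromy. If $s$ also varies, in a family over which $z$ and the fixed points are defined, the projective monodromy is finite.
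\end{lemma}

\begin{proof}
(i) For $\nu_*=-(\im\tau)^{-1}\im u$, the form $\eta_{\nu_*}$ is the unique one with imaginary periods. Put
\[
\mathcal E=|\Pi_{\nu_*}|=|\Pi_0|\exp\bigl(\pi\im u\cdot(\im\tau)^{-1}\im u\bigr).
\]
The point $\nu_*$ is critical for $|\Pi_\nu|$ on $\mathbb R^r$. So the differential of $\log\mathcal E$ in the moving points is the real part of (\ref{rauch}) at $\nu_*$, and it does not depend on the cycles.

If $z$ is replaced by $\tilde z$, then $\eta_{\nu_*}$ changes by $\rho\,d\log(dz/d\tilde z)$. The term of (\ref{rauch}) at a moving point then changes by $\Delta(\mu_a)\,d\log(dz/d\tilde z)$. As $\Delta(-\alpha_i)=0$, we see that $\mathcal E$ is a density in $y$ of the weights fixed above, canonical up to a function on $S$.

It follows that a change of choices multiplies $\Pi_0$ by the exponential of a quadratic polynomial in $u$, and changes $u$ affinely. So it preserves $\T_t$, together with its description as the space of sections of an ample line bundle on the torus. (We may assume $\T_t\neq0$.) By Parseval's identity, the integral of $|\Pi_0\theta|^2/\mathcal E^2$ over the torus is $\sum|\theta_\nu|^2$ times a function on $S$. Hence this norm is also canonical up to a function on $S$.

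The theta group of the line bundle acts irreducibly on $\T_t$, with finite image in $PGL(\T_t)$ \cite{Mu}. On coefficients it acts by constant transformations of the form given in Lemma \ref{gauss}(iii). Only finitely many projective maps carry one given finite irreducible group onto another. So the transition matrix between two choices is a constant matrix times a holomorphic function. By invariance of the norm, the matrix can be taken unitary, and the modulus of the function depends only on $s$. Then so does the function.

(ii) The second claim follows from the same finiteness. For fixed $s$, the monodromy group is generated by finitely many transformations as in Lemma \ref{gauss}(iii). They commute up to roots of unity. Each has a power which agrees with a loop of the $y_l$ up to a root of unity. So the group is finite.
\end{proof}

By (i), the flat bundle $\T$ is also defined where a screening point meets a critical point or a pole of $z$.

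A holomorphic \emph{form with values in $\LL$} is a collection of holomorphic $\T$-valued forms $\Omega(f_{i_1},t_1;\dots;f_{i_N},t_N)$ in the variables $t$, one for each neutral colouring, extended multilinearly in the $f$'s. It must be alternating in the pairs $(f_{i_a},t_a)$, and unchanged when one pair is replaced by $(\gamma f_{i_a},\gamma t_a)$. These conditions define a local system $\LL$ on $\Conf_s$ with finite monodromy. We write
\[
\Omega=\sum_\nu\Omega_\nu\Pi_\nu .
\]

\subsection{Forms of the First Kind}

The $\Omega_\nu$ are single-valued on a finite cover of $\Conf_s$. We say that $\Omega$ is \emph{of the first kind} if they extend holomorphically to a smooth projective compactification $Y_s$ of this cover. The condition does not depend on the cover or on $Y_s$. We denote the space of such $j$-forms by $H^{j,0}(\Conf_s,\LL)$.

The configuration space of $\Sigma$ has a compactification with normal crossing boundary, by stable pointed curves. Its boundary divisors correspond to \emph{clusters}: sets of screening points which collide at a marked point, or at a variable unramified centre. Choose $z$ to be a coordinate there, and scale the distances to the centre by $\epsilon$. Let $\mu$ be the charge of the marked point, or $0$ in the second case. Let $\mu'$ be the average of $\mu-\sum\alpha_{i_a}$ over the stabilizer, the sum being over the cluster. Put
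\[
\delta=\Delta(\mu')-\Delta(\mu).
\]

\begin{lemma}\label{criterion}
The form $\Omega$ is of the first kind if and only if, for every cluster and all $y$,
\begin{equation}\label{bound}
\Omega=\sum_{n\geq\delta}\epsilon^n\Omega'_n+\sum_{n>\delta}\epsilon^n\,d\log\epsilon\wedge\Omega''_n ,
\end{equation}
where $\Omega'_n,\Omega_n''$ involve neither $\epsilon$ nor $d\epsilon$. In this case $\sum_\nu\Omega_\nu\Pi_\nu W_\nu(x_1,\dots,x_l)$ also satisfies (\ref{bound}).
\end{lemma}

\begin{proof}
Put the centre at $z=0$ and keep the cycles away from it. By (\ref{rauch}) and the residue theorem,
\[
2\kappa\,\epsilon\,\partial_\epsilon\log\Pi_0=\frac1{2\pi i}\oint z\frac{(\eta_0,\eta_0)}{dz}-(\mu,\mu)-\sum_a(\alpha_{i_a},\alpha_{i_a}),
\]
where the contour is a fixed circle around the cluster. The integral term tends to $(\mu',\mu')$. Since $(\alpha_i,\alpha_i)=2(\rho,\alpha_i)$, the right side tends to $2\kappa\delta$. The derivatives of $\log\Pi_0$ along the boundary divisor are regular. Thus $\Pi_0$ is $\epsilon^\delta$ times a unit, holomorphic in a root of $\epsilon$.

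The functions $\Pi_\nu/\Pi_0$ and $W_\nu$ are holomorphic at the collision. The coefficients of a theta function are recovered from its values at finitely many $y$, by a matrix which is also holomorphic there. So (\ref{bound}) holds exactly when all $\Omega_\nu$ become holomorphic, at generic points of the divisor, after taking a root of $\epsilon$. This also gives the last assertion.

If this holds for all divisors, then by Hartogs' theorem the $\Omega_\nu$ are holomorphic on the local covers obtained by taking roots of all boundary equations. Choose $Y_s$ mapping to the compactification. Near a generic point of any divisor of $Y_s$, the map lifts to such a local cover after ramifying along the divisor. Hence the $\Omega_\nu$ have no pole there. The converse is clear.
\end{proof}

\section{The Bosonization Construction}

In this section the vectors $E_{j_l}$ are inserted at the $y_l$ in every correlator.

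\begin{lemma}\label{wick}
Let $w$ be a product of $H$-primary vectors at the fixed points and the screening points. Assume that its charges are $\mu_j$ at the marked points, $0$ at the other fixed points, and $-\alpha_{i_a}$ at $t_a$. If the colouring is not neutral, all the correlators below vanish. If it is neutral, there are coefficients $\Psi_\nu(w)$, independent of $y$, such that for all $l\geq0$
\[
\langle H(x_1)\cdots H(x_l)\,w\rangle=\sum_\nu\Psi_\nu(w)\,\Pi_\nu W_\nu(x_1,\dots,x_l).
\]
\end{lemma}

\begin{proof}
By (\ref{anomaly}), the form $\langle H(x)w\rangle$ has simple poles with residues $\mu_a\langle w\rangle$. The residue theorem gives the first claim, and the same argument works with further $H$'s inserted.

In the neutral case, $\langle H(x)w\rangle-\langle w\rangle\eta_0(x)$ is holomorphic, say $2\pi i\,J\cdot\omega$. Since $L_{-1}'E_i=0$, we have $L_{-1}E_i=H_{\alpha_i^\vee,-1}E_i$. So the derivative of a correlator in one of the points $y$ is the constant term there of an insertion of $H_{\alpha_i^\vee}$. With (\ref{rauch}) this gives
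\[
d_y\bigl(\langle w\rangle/\Pi_0\bigr)=2\pi i\,\Pi_0^{-1}J\cdot d_yu .
\]
By Lemma \ref{gauss}(ii), $\langle w\rangle\in\T_t$. This defines $\Psi_\nu(w)$ and proves the case $l=0$.

We proceed by induction on $l$. The two sides have the same poles in $x_1$, so their difference is a holomorphic form on $Z$. By (\ref{translate}) and the formula for $l-1$, this form vanishes at the points of $Z$ defined by the $y$'s. These form a non-special divisor, so the difference is zero.
\end{proof}

For $x\in\n_-$ put
\[
\Phi_x(t)=c^x(t)+\kappa^{-1}dt\,F_x(t),\qquad \Phi_i=\Phi_{f_i}.
\]
Differentials anticommute with odd operators, so $\Phi_x$ is odd. It does not depend on the coordinate. Let $v=\bigotimes v_j$. To $\psi\in\V_s$ we attach
\[
\Omega_\psi=\langle\Phi_{i_1}(t_1)\cdots\Phi_{i_N}(t_N)\,v\rangle .
\]

\begin{theorem}\label{regular}
The form $\Omega_\psi$ belongs to $H^{p,0}(\Conf_s,\LL)$.
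\end{theorem}

\begin{proof}
By Lemma \ref{wick} it is a form with values in $\LL$. Only terms with exactly $D$ factors $c^i$ contribute, so its degree is $p$. It remains to check (\ref{bound}).

Consider a cluster $t_1,\dots,t_l$ at $P_j$. Let $w_n$ be the component of $\Phi(t_1)\cdots\Phi(t_l)v_j$ whose weight exceeds that of $v_j$ by $n$. It is a vector-valued form, homogeneous of degree $n$, and it gives the term of order $\epsilon^n$ in $\Omega_\psi$. By Lemma \ref{vectors}(ii), $w_n=0$ for $n<\delta$, and $G_0w_\delta=0$.

Let $\iota$ be contraction with $\epsilon\partial_\epsilon$. In the coordinate centred at $P_j$,
\[
[G_0,\Phi_i(t)]_+=\kappa^{-1}tF_i(t)=\iota\,\Phi_i(t).
\]
Both operations are odd derivations, and $G_0v_j=0$. Hence $\iota w_\delta=G_0w_\delta=0$, which is (\ref{bound}).

For a cluster with variable centre $x$, form $w_n$ from the vacuum and the differences $t_a-x$. The term of order $\epsilon^n$ is then obtained by inserting $(1+dx\,G_{-1})w_n$ at $x$, and the same argument applies.
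\end{proof}

Locally on $S$, the compactified configuration spaces form a smooth family with relative normal crossing boundary. Their normalizations in the finite cover are locally products over $S$. Canonical resolution therefore puts the $Y_s$ into a smooth projective family. By Lemma \ref{theta}(i), the resulting Gauss--Manin connection on collections of classes $[\Omega_\nu]$ is well defined up to a scalar $1$-form.

\begin{theorem}\label{flat}
The map $\psi\mapsto([\Omega_{\psi,\nu}])_\nu$ takes the projective connection on $\V$ to the Gauss--Manin connection.
\end{theorem}

\begin{proof}
We may restrict to a disc in $S$. Let $\psi$ satisfy (\ref{horizontal}), and let $w$ be as in Lemma \ref{wick}. That lemma, for $l\leq2$, gives
\[
\langle T^H(x)w\rangle=\sum_\nu\Psi_\nu(w)\Pi_\nu\left(\frac{(\eta_\nu,\eta_\nu)}{2\kappa\,dz^2}-\frac1\kappa\,\partial_z\frac{(\rho,\eta_\nu)}{dz}+\varpi^{\rm reg}(x)\right).
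\]
Here $\varpi^{\rm reg}$ comes from the regular part of $\varpi$ on the diagonal. It is independent of the moving points and regular at them.

Take residues at the $P_a$. The second term has none, and the first gives $d\Pi_\nu$ by (\ref{rauch}). The third contributes a scalar $1$-form on $S$, independent of $\psi$ and $w$, and we choose $\chi$ to cancel it. The operators $T_a'$ preserve $H$-primary vectors and charges, and kill the $E_{j_l}$. Comparing Fourier coefficients in (\ref{horizontal}), we get
\begin{equation}\label{coset}
d\Psi_\nu(w)=\Psi_\nu(\mathbf Tw),\qquad\mathbf T=\sum_adz_a\,T_a',
\end{equation}
where the sum is over the fixed points and the screening points.

Let $\mathbf G=\sum dz_a\,G_a$ and $w=v\otimes c^{i_1}\otimes\dots\otimes c^{i_N}$. On the total space of the family of open covers, define
\[
\widetilde\Omega_\nu=\Psi_\nu(e^{\mathbf G}w).
\]
Its restriction to a fibre is $\Omega_{\psi,\nu}$. By (\ref{KS}) we have $[Q_0,\mathbf G]=-\mathbf T$, where $Q_0$ acts on all factors, and $\mathbf T$ commutes with $\mathbf G$. Since $Q_0w=0$, equation (\ref{coset}) gives
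\[
d\widetilde\Omega_\nu=\Psi_\nu(\mathbf Te^{\mathbf G}w)=-\Psi_\nu(Q_0e^{\mathbf G}w)=0 .
\]
The last step is the residue theorem for the invariant $1$-form $\langle Q(x)\cdots\rangle$, together with $Q_0E_i=0$.

Thus the class of $\Omega_{\psi,\nu}$ is flat in $H^p(Y_s^\circ)$, where $Y_s^\circ\subset Y_s$ is the open part on which the screening points avoid each other and the fixed points. The kernel of $H^p(Y_s)\to H^p(Y_s^\circ)$ is a flat Hodge substructure without $(p,0)$ part \cite{De}. Its orthogonal complement for a polarization is flat, contains $H^{p,0}(Y_s)$, and injects into $H^p(Y_s^\circ)$. By Theorem \ref{regular}, the class is therefore flat in $H^p(Y_s)$.
\end{proof}

\section{Completeness of the Bosonization}

We can now state the main result.

\begin{theorem}\label{main}
For every $s\in S$ and every $m\geq2g_X+1$, the map $\psi\mapsto\Omega_\psi$ is an isomorphism
\[
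\V_s\longrightarrow H^{p,0}(\Conf_s,\LL).
\]
Moreover, $H^{j,0}(\Conf_s,\LL)=0$ for $j<p$.
\end{theorem}

\subsection{Proof of Theorem \ref{main}}

Fix $s$, the points $y_l$, and a point $q$ as in Section \ref{points}. We rebuild a block from a form in three stages. The poles of the form give the Ward identities for $\bor_-$. Its closedness gives those for $\n_+$. One further regularity condition gives integrability.

We first move everything to $q$. Let $\out$ be the Lie algebra of equivariant meromorphic $\g$-valued functions on $X$ with the following properties. They are regular away from the orbits of $q$ and the $y_l$, their values at $P_1,\dots,P_n$ lie in $\bor_+$, and their expansions at $y_l$ lie in
\[
\h[[\zeta]]\oplus\bigoplus_\alpha\zeta^{-(\alpha,\alpha_{j_l}^\vee)}\g_\alpha[[\zeta]] .
\]
Then $\out=\out_-\oplus\out_0\oplus\out_+$, with $\out_+$ as before. The affine factors of the $v_j$ and $E_{j_l}$ span a line preserved by $\out$. Tensoring with this line, we let $\out$ act on the modules $V^k(\g)$ and $L_k(\g)$ placed at $q$.

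\begin{lemma}\label{onepoint}
Restriction identifies $\V_s$ with the space of $\out$-invariant functionals on $L_k(\g)$.
\end{lemma}

\begin{proof}
At $P_j$ and $y_l$, consider the modules induced from these lines and the local subalgebras just described. They are Verma modules and spectral flows of $V^k(\g)$. Functions with poles along $\Gamma q$ have arbitrary jets at the other points. So, by Frobenius reciprocity, an $\out$-invariant functional on $L_k(\g)$ extends uniquely to a block with these modules.

Insert a vector of the maximal ideal of $V^k(\g)$ at a further point. The correlator has zero expansion at $q$, so it vanishes. Hence the block factors through the largest quotients of the induced modules which are (twisted) $L_k(\g)$-modules. These quotients are integrable \cite[Section 5]{Li}, and therefore equal $\mathcal H_j$ and $L_k(\g)$. Propagation of vacua finishes the proof.
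\end{proof}

Next we need Serre's theorem for current algebras.

\begin{lemma}\label{serre}
Let $R$ be a unital supercommutative $\C$-algebra. Then $\n_-\otimes R$ is generated by elements $f_i(r)$, linear in $r\in R$, with defining relations
\[
[f_i(r),f_j(r')]=[f_i(rr'),f_j(1)],\qquad (\ad f_i(1))^{1-a_{ij}}f_j(r)=0\quad(i\neq j).
\]
\end{lemma}

\begin{proof}
We follow Serre's argument. Let $\mathfrak L_-$ be the algebra so presented, and $\mathfrak L_+$ its analogue with generators $e_i(r)$. By skew-symmetry, the first relation for $i=j$ says that the $f_i(r)$ commute. Hence, modulo the first relation, $\ad f_i(r_1)\cdots\ad f_i(r_l)f_j(r)$ depends only on $r_1\cdots r_lr$.

Consider the Lie superalgebra generated by the $e_i(r)$, the $f_i(r)$ and $\h\otimes R$, subject only to the brackets of $\g\otimes R$ which involve $\h\otimes R$, or one $e$ and one $f$. Its positive and negative parts are free. Each $e_l(r'')$ kills the first relation. Modulo the first relation it kills the second, by the usual $\mathfrak{sl}_2$ computation and the remark above. The ideal generated by the relations is also stable under $\h\otimes R$.

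So the quotient by these relations and their positive analogues is $\mathfrak L_-\oplus(\h\otimes R)\oplus\mathfrak L_+$. On it $\ad e_i(1)$ and $\ad f_i(1)$ are locally nilpotent, so the Weyl group permutes its weight spaces. A non-zero weight all of whose conjugates are positive or negative is conjugate to a multiple of a simple root. The weight space of $l\alpha_i$ is $R$ for $l=1$ and zero for $l>1$. Hence the map to $\g\otimes R$ is an isomorphism.
\end{proof}

We apply this to the algebra of forms $R=\C((z))\oplus\C((z))dz$. The operators
\[
x(r)=\kappa\Res\, r\wedge\Phi_x,\qquad x\in\n_-,\ r\in R,
\]
are the modes of $F_x$ and $\kappa c^x$, and they represent $\n_-\otimes R$.

Let $M\subset V^k(\g)\otimes\Lambda$ be the subalgebra generated by $H$, the $F_i$ and the $c^i$. By the PBW theorem, it is the vacuum module of the semidirect product of the Heisenberg algebra with $\n_-\otimes R$. It lies in $V(\bor_-)\otimes\Lambda$, where $V(\bor_-)\subset V^k(\g)$ is generated by $\bor_-$. By (\ref{KS}),
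\begin{equation}\label{Qphi}
[Q_0,\Phi_i(t)]_+=-dt\wedge\bigl(\partial_t\Phi_i(t)+\kappa^{-1}:\!H_{\alpha_i}\Phi_i\!:(t)\bigr),
\end{equation}
so $M$ is stable under $Q_0$.

Let $\Omega$ be a form of the first kind. Guided by Lemma \ref{wick}, we \emph{define} correlators by
\begin{equation}\label{fake}
\langle H(x_1)\cdots H(x_l)\,\Phi_{i_1}(t_1)\cdots\Phi_{i_N}(t_N)\rangle_\Omega=\sum_\nu\Omega_\nu\Pi_\nu W_\nu(x_1,\dots,x_l),
\end{equation}
and by zero for colourings which are not neutral. For a word in the modes of $H$ and the $\Phi_i$, let $\varphi_\Omega$ of that word be the corresponding iterated residue of (\ref{fake}) at $q$. The circles are nested in the order of the word, with the leftmost outermost.

\begin{lemma}\label{functional}
This rule defines a functional $\varphi_\Omega$ on $M$, with the following properties.

(i) $\varphi_\Omega$ determines $\Omega$, and $\varphi_{\Omega_\psi}$ is the restriction of $\psi\otimes\psi_\Lambda$.

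(ii) $\varphi_\Omega$ satisfies the same Ward identities as a block for $H(\out_0)$, $F(\out_-)$ and $c(\out_+^\perp)$.

(iii) $\varphi_\Omega(Q_0M)=0$.

(iv) If $\alpha_i$ is long, $\varphi_\Omega$ vanishes on the submodule of $M$ generated by $F_{i,-1}^\kappa\vac$.
\end{lemma}

\begin{proof}
The poles of $W_\nu$ give the commutation relations involving $H$. We obtain the others from (\ref{bound}).

For a cluster of two points, $\delta=(\alpha_i,\alpha_j)/\kappa>-1$. The exponents in (\ref{bound}) are integers here, so the pole is logarithmic, and there is no pole if $i=j$. The commutator of $f_i(r)$ and $f_j(r')$ is computed by the residue along the diagonal. It therefore depends only on $rr'$.

For a cluster of $1-a_{ij}$ points of colour $i$ and one of colour $j$, we have $\mu'=s_is_j\rho-\rho$, and so $\delta=0$. The iterated residue which computes $(\ad f_i(1))^{1-a_{ij}}f_j(r)$ is an integral of $\Omega_0''$, which is zero.

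By Lemma \ref{serre}, all relations hold. The correlators are regular at $q$ in each variable, and the non-negative modes of the generators generate the annihilator of the vacuum in our Lie superalgebra. So $\varphi_\Omega$ is defined on $M$.

(i) The functional determines (\ref{fake}). Taking $A$-periods in the $x$'s gives all derivatives of the theta function $\Omega/\Pi_0$ at one point $u$, and hence $\Omega$. The second claim is Lemma \ref{wick}.

(ii) We apply the residue theorem to the outermost variable. For $H$, the residues of $\eta_\nu$ are the required ones. For $x\in\g_{-\alpha}$, an insertion of $\Phi_x(t)$ is defined by an iterated residue. By the relations just proved, it is linear and equivariant in $x$. We must bound its poles at $y_l$ and $P_j$.

Near $y_l$, multiplying by $\prod_a(t_a-y_l)^{(\alpha_{i_a},\alpha_{j_l}^\vee)}$ removes the zeros and poles of $\Pi_\nu$ along $t_a=y_l$. The relations of $\n_-\otimes R$ hold near any point. So under the iterated residue this factor becomes $(t-y_l)^{(\alpha,\alpha_{j_l}^\vee)}$, and the pole of $\Phi_x(t)$ is bounded by $\mathcal D_\alpha$.

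Near $P_j$ we must show that the modes $c^x_n$ and $F_{x,n}$ with $n>0$ do not occur. They are the terms of order $\epsilon^{-n}$ for a cluster of total weight $\alpha$. Let $\bar\alpha\neq0$ be the $\Gamma_j$-average of $\alpha$. If equivariance allows the mode $n$, then $b_{\alpha,-n}v_j\neq0$. Lemma \ref{vectors}(ii) then gives $n\geq\Delta(\mu_j+\bar\alpha)-\Delta(\mu_j)$. Hence
\[
\delta=\Delta(\mu_j-\bar\alpha)-\Delta(\mu_j)\geq\frac{(\bar\alpha,\bar\alpha)}\kappa-n>-n ,
\]
and the mode is excluded by (\ref{bound}).

(iii) The operator $Q_0$ commutes with $H$. By (\ref{Qphi}) and (\ref{translate}), applying it to the left side of (\ref{fake}) gives $-\sum_\nu(d\Omega_\nu)\Pi_\nu W_\nu$. This is zero, because holomorphic forms on a smooth projective variety are closed.

(iv) For a cluster of $\kappa$ points of colour $i$ we have $\delta=\kappa-1$. The form has no poles along the diagonals of this cluster. The value of the coefficient of $dt_1\cdots dt_\kappa$ at $t_1=\dots=t_\kappa$ contributes to $\Omega''_{\kappa-1}$, so it vanishes.
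\end{proof}

We now use the language of formal groups. Let $\A$ be a variable local Artinian $\C$-algebra with maximal ideal $\m$. A \emph{point} is a vector $a\exp(\xi)\vac\in V^k(\g)\otimes\A$ with $a\in1+\m$ and $\xi\in\g((z))\otimes\m$. It is a \emph{$B$-point} if $\xi$ can be taken in $\bor_-((z))\otimes\m$.

By the PBW theorem, a functional on $V^k(\g)$ is the same as an $\A$-valued function on points which is natural in $\A$ and homogeneous of degree one in $a$. The same holds for $V(\bor_-)$ and $B$-points.

Through $H$ and $F$, an element $\xi\in\bor_-((z))\otimes\m$ exponentiates to an operator $\beta\otimes\beta'$, where $\beta$ acts on $V^k(\g)\otimes\A$ and $\beta'$ on $\Lambda\otimes\A$. The coefficients of the vectors $\beta\vac\otimes\beta'\lambda$, with $\lambda\in\Lambda_c$ and $\xi\in z^{-1}\bor_-[z^{-1}]\otimes\m$, span $M$.

\begin{lemma}\label{divide}
Let $\Omega\in H^{j,0}(\Conf_s,\LL)$. If $j<p$, then $\Omega=0$. If $j=p$, there is a unique functional $\psi_B$ on $V(\bor_-)$ with $\varphi_\Omega=(\psi_B\otimes\psi_\Lambda)|_M$. It is invariant under $\out_-\oplus\out_0$.
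\end{lemma}

\begin{proof}
Consider the two functionals
\[
\lambda\mapsto\varphi_\Omega(\beta\vac\otimes\beta'\lambda),\qquad \lambda\mapsto\psi_\Lambda(\beta'\lambda)
\]
on the exterior algebra $\Lambda_c\otimes\A$. They have degrees $N-j$ and $D$. Both vanish on the ideal generated by the creation parts of $\beta'^{-1}c(\out_+^\perp)\beta'$.

Modulo $\m$, the quotient by this ideal is $\bigwedge\zm^*$. By Nakayama's lemma, the quotient is zero in degrees above $D$ and cyclic in degree $D$. So $\varphi_\Omega=0$ if $j<p$, and then $\Omega=0$.

By (\ref{ghost}), the second functional maps the degree $D$ part onto $\A$, hence isomorphically. If $j=p$, the first is therefore a unique multiple of the second. We call this multiple $\psi_B(\beta\vac)$. This proves existence and uniqueness. Both $\varphi_\Omega$ and $\psi_\Lambda$ satisfy their Ward identities for $\out_-\oplus\out_0$, so by uniqueness $\psi_B$ does too.
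\end{proof}

The next step is where closedness enters.

\begin{lemma}\label{extend}
The functional $\psi_B$ extends uniquely to an $\out$-invariant functional $\psi$ on $V^k(\g)$.
\end{lemma}

\begin{proof}
Let $\pi=\beta\vac$ be a $B$-point. We first show that
\begin{equation}\label{tangent}
\xi\in\out_+\otimes\A,\quad \xi\pi\in V(\bor_-)\otimes\A\quad\Longrightarrow\quad\psi_B(\xi\pi)=0 .
\end{equation}
The hypothesis says that the $\n_+$-component of $\beta^{-1}\xi\beta$ has no pole. By (\ref{onto}), such $\xi$ form a direct summand $\zm_\pi$ of $\out_+\otimes\A$ whose reduction modulo $\m$ is $\zm$.

For $\lambda\in\Lambda$ put $\xi_\lambda=\sum_\alpha e_\alpha\,\psi_\Lambda(c^\alpha(z)\lambda)$. This is an element of $\out_+$. By the residue theorem, $\psi_\Lambda$ kills the image of the cubic term of $Q_0$. Therefore
\[
(1\otimes\psi_\Lambda)\,Q_0(w\otimes\lambda)=\xi_\lambda w,\qquad w\in V^k(\g).
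\]
Apply this to $\pi\otimes\beta'\lambda\in M\otimes\A$, where $\lambda\in\Lambda_c$. Since $Q_0$ preserves $M$, we get $\xi_{\beta'\lambda}\in\zm_\pi$. By Lemma \ref{functional}(iii), $\psi_B(\xi_{\beta'\lambda}\pi)=0$. By (\ref{ghost}), the $\xi_\lambda$ with $\lambda\in\Lambda_c$ of degree $D-1$ span $\zm$. So the $\xi_{\beta'\lambda}$ span $\zm_\pi$, and (\ref{tangent}) follows.

Choose a complement $\zm'$ to $\zm$ in $\out_+$. By (\ref{onto}) and induction on the powers of $\m$, every point is uniquely of the form $\exp(\xi)\pi$, with $\xi\in\zm'\otimes\m$ and $\pi$ a $B$-point. An invariant extension must satisfy
\[
\psi(\exp(\xi)\pi)=\psi_B(\pi),
\]
and we take this as the definition.

For invariance it suffices to prove the following: if $\xi\in\out\otimes\m$, and both $\pi$ and $\exp(\xi)\pi$ are $B$-points, then $\psi_B$ has the same value on them. For $\sigma\in\C$ write $\exp(\sigma\xi)\pi=\exp(\xi_\sigma)\pi_\sigma$ as above. Then $\pi_\sigma$ is a polynomial path of $B$-points, and by uniqueness it joins $\pi$ to $\exp(\xi)\pi$.

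Its derivative lies in $V(\bor_-)\otimes\A$ and has the form $(\xi'+\xi'')\pi_\sigma$, with $\xi'\in(\out_-\oplus\out_0)\otimes\m$ and $\xi''\in\out_+\otimes\m$. The functional $\psi_B$ kills $\xi'\pi_\sigma$ by Lemma \ref{divide}, and $\xi''\pi_\sigma$ by (\ref{tangent}). So $\psi_B(\pi_\sigma)$ is constant.
\end{proof}

\begin{lemma}\label{integrable}
The functional $\psi$ factors through $L_k(\g)$.
\end{lemma}

\begin{proof}
Let $\alpha_i$ be a long simple root. Let $\mathbf c$ be a product of modes of $c$ with $\psi_\Lambda(\mathbf c\vac)\neq0$, and let $F'$ be the ghost part of $F_{i,-1}$. Then
\[
\varphi_\Omega\bigl((\beta\otimes\beta')\,\mathbf c\,e^{\sigma F_{i,-1}}\vac\bigr)=\psi_B\bigl(\beta e^{\sigma f_{i,-1}}\vac\bigr)\cdot\psi_\Lambda\bigl(\beta'\mathbf c\,e^{\sigma F'}\vac\bigr).
\]
Invariance under the constant $\rho^\vee\in\out_0$ bounds the degree in $\sigma$ of each factor. So the factors are polynomials in $\sigma$ over the ring of formal power series in the coordinates of $\log\beta$, which is an integral domain. The second factor is non-zero, and the product has degree less than $\kappa$ by Lemma \ref{functional}(iv). Hence
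\[
\psi_B(\beta w)=0\quad\text{for all }\beta,\qquad\text{where } w=f_{i,-1}^\kappa\vac .
\]
Since $(\ad f_i)^3=0$, the vector $w$ is killed by $z^2\n_+[[z]]$. By (\ref{onto}),
\[
\g((z))=\out_++\bor_-((z))+z^2\n_+[[z]],
\]
and every element of the formal loop group factors accordingly. So $\psi$ vanishes on the submodule generated by $w$. Applying $e_{\alpha_i,1}$ repeatedly, we see that this submodule contains $f_{i,-1}^{k+1}\vac$. This vector generates the kernel of $V^k(\g)\to L_k(\g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The vanishing for $j<p$ is part of Lemma \ref{divide}.

Let $\Omega\in H^{p,0}(\Conf_s,\LL)$. Lemmas \ref{divide}, \ref{extend}, \ref{integrable} and \ref{onepoint} give $\psi\in\V_s$ with $\varphi_\Omega=(\psi\otimes\psi_\Lambda)|_M$. By Lemma \ref{functional}(i), $\Omega=\Omega_\psi$.

If $\Omega_\psi=0$, then $\psi\otimes\psi_\Lambda$ vanishes on $M$. The uniqueness statements in Lemmas \ref{divide}, \ref{extend} and \ref{onepoint} then give $\psi=0$.
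\end{proof}

\subsection{Consequences}

\begin{theorem}\label{consequences}
(i) The whole Hodge bundle $H^{p,0}(\Conf,\LL)$ is preserved by the Gauss--Manin connection. It is isomorphic to $\V$ as a projectively flat bundle.

(ii) Let $\vartheta$ be the sum over the screening points of the pull-backs of an area form of total area $1$ on $\Sigma$. Then
\[
\|\psi\|^2=i^{p^2}\int_{\Conf_s}\sum_\nu\Omega_{\psi,\nu}\wedge\overline{\Omega_{\psi,\nu}}\wedge\vartheta^{D},
\]
with $\nu$ taken modulo periods, is a Hermitian metric on $\V$. It is well defined up to a function on $S$, and it is projectively parallel.

(iii) After a dominant \'etale base change $S'\to S$, the flat bundle $\mathbb P(\V)$ embeds linearly in $\mathbb P(H^p(\mathcal Y/S'))$, for a smooth projective family $\mathcal Y\to S'$. The image is of type $(p,0)$.
\end{theorem}

\begin{proof}
Part (i) combines Theorems \ref{flat} and \ref{main}.

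(ii) Up to a constant, the integral is a sum of cup products on $Y_s$ with a flat class. So it converges, and it is parallel by Theorem \ref{flat}. It is positive because $\Omega_\psi\neq0$ for $\psi\neq0$, and $\vartheta$ is a K\"ahler form on $\Conf_s$. Lemma \ref{theta}(i) gives independence of the choices.

(iii) Choose $S'$ over which $z$ and the fixed points are defined, and over which the family of open configuration spaces has a section. The fundamental group of this family is then a semidirect product. By Lemma \ref{theta}(ii), after a finite cover of $S'$ the section has trivial projective monodromy in $\LL$.

The fundamental group of the section and the kernel of the monodromy of a fibre generate a subgroup of finite index. It defines an algebraic finite \'etale cover, on which the $\Omega_{\psi,\nu}$ are defined up to a common factor pulled back from $S'$. Compactify this cover as before, take one copy for each $\nu$ which occurs, modulo periods, and apply (i).
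\end{proof}

\noindent\textbf{Remark:} The rank of $\V$ is given by the twisted Verlinde formula of \cite{DM}. By Theorem \ref{main}, this formula computes the Hodge number $h^{p,0}(\Conf,\LL)$.

\section{The Case of $A_2^{(2)}$}

Let $\g=\mathfrak{sl}_3$, with highest root $\alpha_{12}=\alpha_1+\alpha_2$ and $N_{\alpha_1\alpha_2}=1$. Let $\Gamma=\mathbb Z/2$ act on $\g$ by the diagram automorphism, and on $X=\mathbb P^1$ by $t\mapsto-t$. Then $\kappa=k+3$, and the screening fields are
\[
\Phi_1=c^1+\kappa^{-1}dt\,(f_1-c^{\alpha_{12}}b_{\alpha_2}),\qquad
\Phi_2=c^2+\kappa^{-1}dt\,(f_2+c^{\alpha_{12}}b_{\alpha_1}).
\]

At $0$ and $\infty$ we place integrable $A_2^{(2)}$-modules with highest weights $j_0\alpha_{12}/4$ and $j_\infty\alpha_{12}/4$. Here $0\leq j_0,j_\infty\leq k$, and both are congruent to $k$ modulo $2$. The twisted ghost vacuum has charge $-3\alpha_{12}/4$. At further points $P_l\in\C^\times$ we place untwisted modules with highest weights $\lambda_l$. For $m\geq1$ we find
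\[
N=4m\kappa+1+\frac{j_0+j_\infty}2+\sum_l(\lambda_l,\alpha_{12}),\qquad D=8m+1 .
\]
We have $Z\cong X$, so we may give every screening point the colour $1$. There are no holomorphic differentials, and $\LL$ has rank one. Up to a symmetric rational function of $t$, the function $\Pi_0^{-1}$ equals
\[
\ell(t)=\prod_{a<b}\frac{(t_a+t_b)^{1/\kappa}}{(t_a-t_b)^{2/\kappa}}\ \prod_at_a^{j_0/2\kappa}\ \prod_{a,l}(t_a-P_l)^{(\lambda_l,\alpha_1)/\kappa}(t_a+P_l)^{(\lambda_l,\alpha_2)/\kappa}.
\]
Theorem \ref{main} says that the twisted conformal blocks are exactly the alternating rational $(N-D)$-forms $\Xi$ in $t_1,\dots,t_N$ for which $\ell\,\Xi$ is of the first kind. By Theorem \ref{flat}, the periods of $\ell\,\Xi$ solve the orbifold Knizhnik--Zamolodchikov equations, up to a scalar factor.

\medskip
\noindent\textbf{Remark:} The smallest example is $\g=\mathfrak{sl}_2$, $\Gamma=1$, $k=m=1$, with the vacuum module on $\mathbb P^1$. Then $N=4$ and $p=1$, and the unique block corresponds to
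\[
\prod_{a<b}(t_a-t_b)^{1/3}\sum_a\frac{dt_a}{\prod_{b\neq a}(t_a-t_b)} .
\]
Up to a constant, this is the pull-back under the cross-ratio of $d\lambda/(\lambda(1-\lambda))^{2/3}$, the holomorphic differential on an elliptic curve.

\end{document}
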